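\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\II}{\mathcal I}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\Pm}{\mathrm{Pm}}
\newcommand{\la}{\lambda}
\newcommand{\br}[1]{\langle #1\rangle}

\title[The small-scale turbulent dynamo]{The small-scale turbulent dynamo and its growth rate for the random velocity model with controlled sweeping}
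\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 76W05; Secondary 76F25, 60G60, 35R60}
\keywords{Fluctuation dynamo, magnetic Prandtl number, Kazantsev model, random velocity fields, sweeping, Kubo number}

\begin{document}

\begin{abstract}
We prove that a random H\"older continuous velocity with Kolmogorov scaling, finite correlation times and controlled sweeping is a kinematic dynamo at every magnetic Prandtl number. For each small Kubo number, the mean magnetic energy grows at an exponential rate comparable to $\min(\Rey,\Rm)^{1/2}$. In the whole space, so does the energy density of almost every realization.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and motivation}

This paper proves the growth law of the small-scale turbulent dynamo for a random velocity with a full inertial range. A weak magnetic field in an incompressible fluid of resistivity $\eta>0$ obeys the induction equation
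\begin{equation}\label{eq:ind}
 \partial_tB=\curl(u\times B)+\eta\Delta B,\qquad \nabla\cdot B=0,\qquad B(0)=B_0 .
\end{equation}
The question whether homogeneous turbulence amplifies such a field goes back to Batchelor \cite{Ba50}. In terms of the kinetic and magnetic Reynolds numbers, the expected answer is
\begin{equation}\label{eq:law}
 \E|B(t)|^2\sim e^{\gamma t},\qquad \gamma\sim\min(\Rey,\Rm)^{1/2}.
\end{equation}
See \cite{Ri19} for a review.

The exponent comes from counting powers. An eddy of size $\ell$ and speed $\ell^\alpha$ stretches the field at the rate $\ell^{\alpha-1}$, and resistivity damps it at the rate $\eta\ell^{-2}$. The fastest effective eddy therefore sits at the larger of the viscous length and $\eta^{1/(1+\alpha)}$. For $\alpha=1/3$ this gives \eqref{eq:law}. The count does not determine the sign of $\gamma$. The eddies that stretch the field also carry it to scales where it is destroyed, and they do both at the same rate. In the plane the same count applies and there is no dynamo \cite{Ze57}.

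The difficulty is greatest when the magnetic Prandtl number $\Pm=\Rm/\Rey$ is small, as in stars and planetary cores. The resistive length then lies in the inertial range, where the velocity is rough. Schekochihin, Iskakov, Cowley, McWilliams, Proctor and Yousef \cite{S07} found a dynamo in this regime numerically. They left open whether its rate grows like $\Rm^{1/2}$ or stays bounded when $\Rey\gg\Rm\gg1$, and named this the most important remaining question.

The analytical support for \eqref{eq:law} comes from Kazantsev's model \cite{Ka68}, in which the velocity is Gaussian and white in time. If its structure function scales like $r^\xi$, there is a dynamo for $\xi>1$; see \cite{Vi02,BC04}, and \cite{BR93,BGM24} for rigorous work on this model. The Kolmogorov value $\xi=2/3$ is below the threshold. One usually multiplies the structure function by the lifetime $r^{2/3}$ of an eddy and sets $\xi=4/3$ \cite{VK86,BC04}, but this substitution is a modelling assumption. Finite correlation times have been treated by formal expansions \cite{SK01,BS14,GS24} and by closures \cite{ISB26}.

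For smooth velocities the mathematical theory has recently advanced a long way. Coti Zelati, Sorella and Villringer \cite{CSV26} proved the fast dynamo conjecture on the three-torus, and Rowan \cite{Ro26} obtained a smooth random fast dynamo. A Lipschitz velocity, however, has a growth rate that is bounded as $\eta\to0$. Del Nin, Faraco, Lindberg and Mengual \cite{DFLM26} obtained arbitrarily fast growth by convex integration. Their velocities lie in $L^1_tW^{1,p}_x$ and are constructed together with weak solutions of \eqref{eq:ind}, in a class where uniqueness need not hold. We know of no earlier proof of dynamo action, at any rate, for a homogeneous Kolmogorov ensemble with finite correlation times, in which all scales act at once.

We work with the model introduced by Jimenez, Mayboroda, De Lellis, Spergel and Engelstein \cite{J26} and by Fefferman and Mayboroda \cite{FM26}. Its eddies are renewed at scale-dependent times and are carried by the larger eddies in between. For small Kubo number, Richardson dispersion and anomalous dissipation of a scalar are proved in \cite{FM26}; De Lellis \cite{DL26} treats the Obukhov--Corrsin--Yaglom law. We adapt the corrected observable of \cite{FM26} to quadratic forms in the magnetic field and prove \eqref{eq:law} for this model.

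\subsection{The model}

Fix $0<\alpha<1$ and let $\beta=1-\alpha$. Let $\psi\in C_c^\infty(\R^3)$ be real, radial, nonzero and supported in $\{|x|\le R\}$, and put $W^\nu=e_\nu\times\nabla\psi$ for $\nu=1,2,3$. Given the Kubo number $\kappa>0$, the size and lifetime of generation $j$ are
\[
 \ell_j=2^{-j},\qquad \tau_j=\kappa\,2^{-\lceil\beta j\rceil}\in(\tfrac12\kappa\ell_j^\beta,\kappa\ell_j^\beta].
\]
Let $j_0$ be the least $j\ge0$ with $R\ell_j\le1/4$. The cutoff $J\ge j_0$ plays the role of viscosity. We allow $J=\infty$, with $\ell_\infty=0$.

The velocity is $u=\sum_{j=j_0}^Ju_j$, and we write $u_{<j}$ and $u_{\ge j}$ for its partial sums. On the window $n\tau_j\le t<(n+1)\tau_j$, $n\ge0$, define inductively in $j$
\begin{gather*}
 u_j(x,t)=\ell_j^\alpha\sum_{i\in\Z^3}\sum_{\nu=1}^3\zeta_{i,n}^{j,\nu}\,
 W^\nu\Big(\frac{x-P_{i,n}^j(t)}{\ell_j}\Big),\\
 \dot P_{i,n}^j=u_{<j}(P_{i,n}^j,t),\qquad P_{i,n}^j(n\tau_j)=\ell_j(i+\xi_{i,n}^j).
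\end{gather*}
The shifts $\xi$ are uniform in $[0,1)^3$. The coefficients $\zeta$ have mean zero and variance $\sigma^2>0$, and satisfy $|\zeta|\le M$. We treat two ensembles.
\begin{itemize}
\item[(T)] \emph{Torus.} The shift $\xi_{i,n}^j$ does not depend on $i$, and $\zeta_{i,n}^{j,\nu}$ depends on $i$ only modulo $2^j\Z^3$. Apart from these identifications all variables are independent.
\item[(W)] \emph{Whole space.} All variables are independent, and the coefficients have a common law.
\end{itemize}
Ensemble (T) is that of \cite{FM26}, with a smooth profile and continued to all $t\ge0$. We do not need the monotonicity hypothesis (ND) of that paper. Neither ensemble has mean helicity. Since $\tau_j/\tau_{j+1}\in\{1,2\}$, a generation is always renewed together with all finer ones.

\subsection{Main results}

A \emph{seed} is a deterministic, real, divergence-free, $\Z^3$-periodic field $B_0\in L^2_{\rm loc}$. It may or may not have mean zero. For the solution of \eqref{eq:ind} put
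\[
 \mathsf E(t)=\E\int_{[0,1]^3}|B(x,t)|^2\dd x .
\]
The relevant length and rate are
\[
 \ell_*=\max\big\{\ell_J,(\eta/\kappa)^{1/(1+\alpha)}\big\},\qquad \gamma_*=\kappa\,\ell_*^{-\beta}.
\]

\begin{theorem}\label{thm:main}
There are $\kappa_0,c,C>0$, depending only on $\alpha,\psi,R,M,\sigma$, such that the following holds in both ensembles. Let $0<\kappa\le\kappa_0$, $j_0\le J\le\infty$ and $\eta>0$, and suppose that $\ell_*\le c$. If the seed satisfies
\begin{equation}\label{eq:seed}
 \sum_{k\in\Z^3}\min(1,\ell_*^2|k|^2)\,|\widehat B_0(k)|^2\le c\,\mathsf E(0),
\end{equation}
then for every $t\ge0$
\begin{equation}\label{eq:main}
 c\,e^{c\gamma_*t}\,\mathsf E(0)\le\mathsf E(t)\le C\kappa^{-2}e^{C\gamma_*t}\,\mathsf E(0).
\end{equation}
The upper bound holds without \eqref{eq:seed}.
\end{theorem}

Every fixed seed satisfies \eqref{eq:seed} once $\ell_*$ is small. The two rates in \eqref{eq:main} have the same dependence on $\eta$, $J$ and $\kappa$. In Kolmogorov's variables the theorem reads as follows.

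\begin{corollary}\label{cor:K41}
Let $\alpha=1/3$, $\kappa\le\kappa_0$, $\Rm=1/\eta$ and $\Rey=\ell_J^{-4/3}\le\infty$. If $\min(\Rey,\kappa\Rm)\ge C$ and the seed satisfies \eqref{eq:seed}, then \eqref{eq:main} holds with
\[
 \gamma_*=\kappa\min(\Rey,\kappa\Rm)^{1/2}.
\]
In particular, the critical magnetic Reynolds number stays bounded as $\Pm\to0$, and for $\Pm\le1$ the growth rate is comparable to $\kappa^{3/2}\Rm^{1/2}$.
\end{corollary}

In the whole space the expectation can be removed.

\begin{theorem}[A single realization]\label{thm:as}
Consider ensemble {\rm(W)} with $\kappa\le\kappa_0$ and $J\le\infty$. On one event of probability one, for all $\eta>0$, all seeds and all $t\ge0$,
\begin{equation}\label{eq:density}
 \lim_{n\to\infty}\frac1{(2n)^3}\int_{[-n,n]^3}|B(x,t)|^2\dd x=\mathsf E(t).
\end{equation}
\end{theorem}

For $J=\infty$, almost every realization is thus a fixed field $u\in L^\infty_tC^\alpha_x$ that amplifies the energy density of each nonzero seed, for all sufficiently small $\eta$, at a rate comparable to
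\[
 \kappa^{\frac2{1+\alpha}}\,\eta^{-\frac{1-\alpha}{1+\alpha}} .
\]
No periodic or stationary velocity bounded in $C^\alpha$ gives a higher power of $1/\eta$; see Lemma~\ref{lem:apriori}.

These results have three limitations. The velocity is a kinematic model, and nothing is claimed about Navier--Stokes turbulence. The Kubo number is small, although fixed independently of $\eta$ and $J$. On the torus we estimate the mean energy, and not the almost sure Lyapunov exponent, which may be smaller.

\subsection{Outline of the proof}

We use units in which $\ell_*\approx1$ and follow quadratic forms $\br{B,\varphi(D)B}$, where the inner product includes the expectation.

\medskip\noindent
\emph{The Kazantsev operator} (Section~\ref{sec:kaz}). To leading order in $\kappa$, the derivative of such a form is $\kappa\br{B,(\K\varphi)(D)B}$. Here $\K$ is Kazantsev's operator, with a diffusivity that is comparable to $1+r^{1+\alpha}$ but has no exact scaling. Its quadratic form is linear in the diffusivity, so two-sided bounds are enough to produce a positive eigenvalue.

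\medskip\noindent
\emph{Indefinite observables} (Section~\ref{sec:kaz}). The eigenfunction itself is a poor observable, because its gain is too weak at high frequencies to absorb the errors. We subtract a second symbol, on which resistivity acts with a favourable sign. The result is a bounded form whose derivative is positive definite, as in Chetaev's instability theorem.

\medskip\noindent
\emph{A corrected observable} (Sections~\ref{sec:comm} and~\ref{sec:corr}). This is the step taken from \cite{FM26}, a multiscale form of the perturbed test function method \cite{PSV77}. Terms weighted by the remaining lifetimes cancel the evolution between renewals to second order, and sweeping controls the remainder. We keep the weights of \cite{FM26} and replace their scalar derivatives by Lie derivatives of matrix kernels. In our problem the gain of a single scale has no sign. We therefore add a term that spreads each mean jump over its window, so that all scales are summed at the same instant.

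\medskip\noindent
\emph{Scales far below the resistive length} (Section~\ref{sec:corr}). The Laplacian of their correctors is too large, so they cannot be included in the observable. We treat each of them by comparing $B$, in a negative Sobolev norm, with the solution for which that scale and all finer ones are switched off during one window. This gives the uniformity as $\Pm\to0$.

\subsection{Organization and conventions}

Section~\ref{sec:vel} contains the basic estimates and the rescaling. Sections~\ref{sec:kaz}--\ref{sec:corr} carry out the steps above, and Section~\ref{sec:proof} proves the theorems.

Constants may depend on $\alpha,\psi,R,M,\sigma$ and on the test symbols of Section~\ref{sec:kaz}. Only finitely many test symbols are used, and they are chosen in terms of the same parameters. Constants never depend on $\kappa$, $\eta$, $J$, $t$ or the realization. We write $\br k=(1+|k|^2)^{1/2}$, $D=-\mathrm i\nabla$, $\widehat f(k)=\int e^{-\mathrm ik\cdot x}f\dd x$ and $(\nabla v)_{il}=\partial_lv_i$.

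\section{Velocity estimates and the induction equation}\label{sec:vel}

We record the regularity of the velocity, set up one Hilbert space for both ensembles, and pass to the units of the dynamo. The first lemma is the packing argument of \cite{FM26}, where it is credited to De Lellis.

\begin{lemma}\label{lem:reg}
If $\kappa$ is small enough, then $|\nabla^nu_j|\le C_n\ell_j^{\alpha-n}$ for all $j$, all $n\ge0$ and every realization. Hence $u$ is divergence-free and $\sup_t\|u(t)\|_{C^\alpha}\le C$.
\end{lemma}

\begin{proof}
Suppose that the inverse flow of $u_{<j}$ is $2$-Lipschitz during a window of generation $j$. The centers within distance $R\ell_j$ of a point then started in a set of diameter at most $4R\ell_j$. Each lattice cell initially contains one center, so there are at most $(4R+2)^3$ of them. This gives the bound for $u_j$, with constants depending only on $\psi,R,M$.

If the bound holds for all generations below $j$, then $|\nabla u_{<j}|\le C\ell_j^{-\beta}$. The Lipschitz constant in question is then at most $e^{C\kappa}\le2$, which closes the induction. Finally, $\sum_j\min(\ell_j^\alpha,|z|\ell_j^{-\beta})\le C|z|^\alpha$.
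\end{proof}

By induction on $j$, between two renewals of generation $j$ the fields and centers of all generations up to $j$ are smooth in time, with bounded derivatives.

\subsection{Stationary fields}

For $m\in\Z^3$ let $\mathsf T_m$ act on the random data $\omega$ by the relabelling $i\mapsto i+2^jm$ in generation $j$. This action preserves the law, and $u(x+m,t;\omega)=u(x,t;\mathsf T_m\omega)$. It is trivial in (T). In (W) it is a Bernoulli action, hence ergodic.

Call a random field $f$ \emph{stationary} if $f(x+m;\omega)=f(x;\mathsf T_m\omega)$. Let $\HH$ be the Hilbert space of stationary fields with norm
\[
 \|f\|^2=\E\int_{[0,1]^3}|f|^2\dd x .
\]
Since $\E|f(x)|^2$ is periodic, the translations of $\R^3$ form a strongly continuous unitary group on $\HH$. Its spectral calculus defines Fourier multipliers, and the spaces $\HH^n$ with norms $\|f\|_n=\|\br D^nf\|$. Integration by parts produces no boundary terms. The matrix spectral measure of a divergence-free field is carried, at wavevector $k$, by the polarizations orthogonal to $k$.

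For each realization, \eqref{eq:ind} is solved by Picard iteration in
\begin{equation}\label{eq:duhamel}
 B(t)=e^{\eta t\Delta}B_0+\int_0^te^{\eta(t-t')\Delta}\curl(u\times B)(t')\dd t' .
\end{equation}
As $u$ is bounded, the iteration converges in the uniformly local space $L^2_{\rm uloc}$, uniformly in $\omega$, to the unique solution in that class. The solution is measurable, stationary and divergence-free, and $B(t)$ depends only on the data of windows starting before $t$. The same iteration converges in $\HH$ to the variational solution. Thus $B\in C_t\HH\cap L^2_t\HH^1$ and $\partial_tB\in L^2_t\HH^{-1}$ on bounded intervals, and $\mathsf E(t)=\|B(t)\|^2$.

\begin{lemma}\label{lem:apriori}
For any stationary divergence-free velocity bounded in $C^\alpha$, and $t'\ge t$,
\[
 \|B(t')\|\le\exp\big(C\eta^{-\beta/(1+\alpha)}(t'-t)\big)\|B(t)\|,
\]
where $C$ depends only on the H\"older bound.
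\end{lemma}

\begin{proof}
Let $v$ be the mollification of $u$ at the length $h=\eta^{1/(1+\alpha)}$. Then $|\nabla v|\le Ch^{-\beta}$ and $|u-v|\le Ch^\alpha$, so
\begin{align*}
 \tfrac12\tfrac{\mathrm d}{\mathrm dt}\|B\|^2+\eta\|\nabla B\|^2
 &=\br{B,(\nabla v)B}+\br{(u-v)\times B,\curl B}\\
 &\le C(h^{-\beta}+h^{2\alpha}/\eta)\|B\|^2+\eta\|\nabla B\|^2 .
\end{align*}
It remains to note that $h^{2\alpha}/\eta=h^{-\beta}$.
\end{proof}

\subsection{Rescaling}\label{sec:rescale}

Let $\ell$ be the largest power of $2$ not exceeding $\ell_*$. Until the end of the proof of Theorem~\ref{thm:main}, we measure length in units of $\ell$ and time in units of $\ell^\beta$. The norm of $\HH$ is taken as an average over the period cell, so it is unchanged. Generation $j$ now has size $r_j=\ell_j/\ell$. Keeping the letter $\tau_j$ for its lifetime, and putting $\la_j=r_j^{-\beta}$, we have
\begin{equation}\label{eq:scaled}
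 |\nabla^nu_j|\le C_n\la_jr_j^{1-n},\qquad \kappa/2<\tau_j\la_j\le\kappa .
\end{equation}
The rate $\gamma_*$ becomes comparable to $\kappa$. The resistivity becomes $\kappa s$, where $s=\eta/(\kappa\ell^{1+\alpha})$. By the definition of $\ell_*$,
\begin{equation}\label{eq:s}
 0<s<4,\qquad\text{and }s\ge1\text{ if some generation has }r_j<1 .
\end{equation}
If $s\ge s_0>0$, Lemma~\ref{lem:apriori} and $\beta/(1+\alpha)<1$ give
\begin{equation}\label{eq:short}
 \|B(t')\|\le C(s_0)\|B(t)\|\qquad\text{for }t\le t'\le t+\kappa .
\end{equation}

Set $\rho=\kappa^{1/32}$ and $L=\kappa^{-2/\beta}$. A generation is \emph{coarse} if $r_j>L$ and \emph{fine} if $r_j<\rho$. The others form the \emph{band} $\II$, which has $N\le C\log(1/\kappa)$ elements. For $r\in2^\Z$ put $\theta_r=\tau_j\la_j/\kappa$ if $r=r_j$ with $j\in\II$, and $\theta_r=0$ otherwise.

\section{Auxiliary observables and the Kazantsev operator}\label{sec:kaz}

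This section is deterministic. Here $s>0$ and the sequence $\theta=(\theta_r)_{r\in2^\Z}$, with values in $[0,1]$, are free parameters. Lemma~\ref{lem:mode} produces a growing mode of the averaged dynamics, and Proposition~\ref{prop:obs} turns it into observables with a definite gain.

We identify radial functions on $\R^3$ and on $\R^5$ that have the same profile. The five-dimensional description of isotropic solenoidal correlations is classical; the form we need is derived in Lemma~\ref{lem:fresh}. Define Schwartz functions on $\R^5$ by
\[
 m(q)=\frac{\sigma^2}{8\pi^4}\big|\widehat\psi(|q|)\big|^2,\qquad m_r(q)=r^5m(rq).
\]
Since $\widehat\psi$ is analytic, $m>0$ almost everywhere. For radial $\varphi$ put
\begin{gather}
 G_r\varphi(k)=\int_{\R^5}m_r(q)\big[(|k|^2+k\cdot q+|q|^2)\varphi(k+q)-|k|^2\varphi(k)\big]\dd q,\label{eq:G}\\
 \mathcal G_\theta=\sum_r\theta_rr^{1+\alpha}G_r,\qquad
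 \K\varphi=\K_{s,\theta}\varphi=\mathcal G_\theta\varphi-2s|k|^2\varphi .\notag
\end{gather}

\begin{definition}
A \emph{test symbol of order $p\ge0$} is a real radial function $\varphi$ that satisfies $|\partial^\mu\varphi|\le C_\mu\br k^{-p-|\mu|}$ for all $\mu$ and is the Fourier transform of a compactly supported distribution on $\R^3$.
\end{definition}

The constant $1$ has order $0$. If $f\in C_c^\infty(\R^5)$ is real and radial, then $\widehat f$ has every order, as one sees by integrating out two variables. Fix a radial probability density on $\R^3$ whose Fourier transform lies in $C_c^\infty$, and let $\varpi_p$ be its convolution with $\br k^{-p}$. This is a test symbol of order $p$, comparable to $\br k^{-p}$. The difference $\varpi_p-\br k^{-p}$ obeys the derivative bounds of order $p+1$.

We use the norms
\[
 |\varphi|_p=\max_{|\mu|\le2}\sup_k\br k^{p+|\mu|}|\partial^\mu\varphi|,\qquad
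 |\varphi|_*=\max_{|\mu|\le2}\sup_k\br k^2|\partial^\mu\varphi| .
\]

\begin{lemma}\label{lem:G}
\begin{enumerate}[(a)]
\item $|G_r\varphi(k)|\le C_p(r^{-2}+r^{-p-4})|\varphi|_p\br k^{-p}$.
\item $|G_r\varphi(k)|\le C\min(1,r^{-2})|\varphi|_*$.
\item Suppose that $\theta_r=0$ for $r<1$, and let $\Lambda=\frac1{10}\sum_r\theta_rr^{1+\alpha}\int m_r|q|^2$. Then, uniformly in $\theta$,
\[
 \mathcal G_\theta1=10\Lambda,\qquad \mathcal G_\theta\varpi_6=16\Lambda\varpi_6+O(\br k^{-7}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
With $k'=k+q$, the bracket in \eqref{eq:G} is $w(q)-w(0)$, where
\[
 w(q)=(|k'|^2-k'\cdot q+|q|^2)\varphi(k').
\]
We have $|\nabla^2w|\le C|\varphi|_p\br q^2\br{k'}^{-p}\le C|\varphi|_p\br q^{p+2}\br k^{-p}$. Since $m_r$ is even, Taylor's formula gives (a).

For $r\ge1$, (b) is the case $p=0$ of (a). For $r<1$ use $|w|\le C|\varphi|_*(1+|q|^2/|k'|^2)$ and
\[
 \int\frac{m_r(q)|q|^2}{|k+q|^2}\dd q=\int\frac{m(q)|q|^2}{|rk+q|^2}\dd q\le C .
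\]

The first identity in (c) is immediate. For $\varphi=\varpi_6$ we have $|\nabla^3w|\le C\br q^9\br k^{-7}$, and $\sum_r\theta_rr^{1+\alpha}\int m_r\,q\otimes q=2\Lambda I$. Expanding $w$ to second order therefore gives
\[
 \mathcal G_\theta\varphi=\Lambda(10\varphi+2k\cdot\nabla\varphi+|k|^2\Delta\varphi)+O(\br k^{-7}).
\]
In $\R^5$ the operator in parentheses multiplies $|k|^{-6}$ by $10-12+18=16$.
\end{proof}

The series $\sum_rr^{1+\alpha}\min(1,r^{-2})$ converges. By (b), for $s\le4$,
\begin{equation}\label{eq:Kbound}
 \sup_k|\K\varphi|\le C|\varphi|_* ,
\end{equation}
and $(s,\theta)\mapsto\K\varphi$ is continuous from the product topology to $L^\infty$ when $|\varphi|_*<\infty$. By (a) and (b), $\mathcal G_\theta\varpi_2(k)\to0$ as $|k|\to\infty$, uniformly in $\theta$, while $|k|^2\varpi_2\to1$. Hence, for each $s_0>0$, there are $C$ and $k_0$ such that
\begin{equation}\label{eq:damping}
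 \K\varpi_2\le-s_0+C\,\mathbf 1_{\{|k|\le k_0\}}\qquad\text{for all }s\in[s_0,4]\text{ and all }\theta .
\end{equation}

\subsection{A growing mode}

For a dyadic number $\bar r>1$, let $\Theta$ be the compact set of sequences with $\theta_r\ge\frac12$ for $1\le r\le\bar r$. Let $\Theta_+$ be the closed subset on which $\theta_r=0$ for all $r<1$.

\begin{lemma}\label{lem:mode}
If $\bar r$ is large enough, the following holds for all $s\in(0,4]$ and $\theta\in\Theta$. There are $\gamma>0$ and a real radial $f$, with $\br x^nf\in H^2(\R^5)$ for every $n$, such that
\[
 \widehat f>0\ \text{ everywhere},\qquad \K\widehat f=\gamma\widehat f .
\]
If $\theta\in\Theta_+$, then $f$ is a Schwartz function.
\end{lemma}

\begin{proof}
Put $S_1(x)=\int m(q)(1-\cos q\cdot x)\dd q$ and
\[
 S(x)=2s+\sum_r\theta_rr^{1+\alpha}S_1(x/r).
\]
The function $S_1$ is positive away from the origin, is $O(|x|^2)$, and differs from a constant by a Schwartz function. Summing over $r\le|x|$ and $r>|x|$ gives
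\begin{equation}\label{eq:S}
 2s\le S\le8+C|x|^{1+\alpha},\qquad |\nabla S|\le C|x|^\alpha,\qquad |\Delta S|\le C|x|^{-\beta}.
\end{equation}
The term with $r\le|x|<2r$ gives $S\ge c|x|^{1+\alpha}$ for $1\le|x|\le\bar r$. None of these constants depends on $\bar r$, $s$ or $\theta$.

In Steps 1--3 assume that $\theta$ is finitely supported. Then \eqref{eq:G} says that $\K\widehat f$ is the Fourier transform of $\nabla\cdot(S\nabla f)+(\Delta S)f$. This is Kazantsev's operator, and its quadratic form is
\[
 \mathcal E(f)=\int_{\R^5}(\Delta S)f^2-S|\nabla f|^2 .
\]

\emph{Step 1: a trial function.} Fix a nonzero $\chi\in C_c^\infty((0,1))$. Let $\nu=2+\alpha/2$ and $f=|x|^{-\nu}\chi(\log|x|/\log\bar r)$. In $\R^5$ we have $\Delta|x|^{-2\nu}=2\nu(2\nu-3)|x|^{-2\nu-2}$. Therefore, on $1\le|x|\le\bar r$,
\[
 \Delta(f^2)-|\nabla f|^2=|x|^{-6-\alpha}\big(3\nu(\nu-2)\chi^2+O(1/\log\bar r)\big).
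\]
The coefficient $3\nu(\nu-2)$ is positive because $\alpha>0$; this is Kazantsev's condition $\xi=1+\alpha>1$. Since $S$ is comparable to $|x|^{1+\alpha}$ on this annulus,
\[
 \mathcal E(f)=\int S\big(\Delta(f^2)-|\nabla f|^2\big)\ge c\log\bar r-C .
\]
Fix $\bar r$ so that the right side is at least $1$. In the rest of this proof, constants may depend on $s$ but not on $\theta$.

\emph{Step 2: a maximizer.} Let $\gamma$ be the supremum of $\mathcal E$ over real radial $f\in H^1$ with $\|f\|_{L^2}=1$. Step 1 gives $\gamma\ge c$. By \eqref{eq:S} and Hardy's inequality,
\[
 \int|\Delta S|f^2\le s\int|\nabla f|^2+C\int f^2 .
\]
Hence $\gamma\le C$, and maximizing sequences are bounded in $H^1$. The term $\int(\Delta S)f^2$ is weakly continuous on $H^1$, and $\gamma>0$. A weak limit is therefore a maximizer, and it solves
\begin{equation}\label{eq:eigen}
 \nabla\cdot(S\nabla f)+(\Delta S)f=\gamma f .
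\end{equation}
Since $|k|^2+k\cdot q+|q|^2\ge0$, the operator $\K$ is a multiplication operator plus an integral operator with nonnegative kernel. Replacing $\widehat f$ by $|\widehat f|$ thus does not decrease $\mathcal E$, and we may assume that $\widehat f\ge0$.

\emph{Step 3: weighted bounds.} We use Agmon's argument. Test \eqref{eq:eigen} with $w^2f$, where $w=\min(\br x,T)^n$:
\[
 \int S|\nabla(wf)|^2+\gamma\int w^2f^2=\int\big(w^2\Delta S+S|\nabla w|^2\big)f^2 .
\]
By \eqref{eq:S}, the last parenthesis is at most $C_n|x|^{-\beta}w^2$. Outside a ball independent of $T$ and $\theta$, this is at most $\gamma w^2/2$. The integral over that ball is bounded by Step 2. Letting $T\to\infty$ gives $\|\br x^nf\|_{H^1}\le C_n$ for every $n$. Next,
\begin{equation}\label{eq:boot}
 \Delta f=S^{-1}\big(\gamma f-\nabla S\cdot\nabla f-(\Delta S)f\big).
\end{equation}
With \eqref{eq:S} and Hardy's inequality this yields $\|\br x^nf\|_{H^2}\le C_n$. Note also that
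\begin{equation}\label{eq:star}
 |\widehat f|_*\le C\|\br x^5f\|_{H^2},
\end{equation}
because $\br x^{-3}\in L^2(\R^5)$.

\emph{Step 4: general $\theta$.} Apply Steps 1--3 to the truncations of $\theta$. Along a subsequence, the eigenvalues converge to some $\gamma>0$, and the eigenfunctions converge weakly in each weighted $H^2$ space and strongly in $L^1\cap L^2$. The limit $f$ has norm $1$ and $\widehat f\ge0$. By Lemma~\ref{lem:G}(b), \eqref{eq:star} and dominated convergence, $\K\widehat f=\gamma\widehat f$ pointwise.

If $\widehat f(k)=0$, then $G_r\widehat f(k)>0$ for every $r$, since $m_r>0$ almost everywhere. This contradicts the eigenvalue equation, so $\widehat f>0$. Finally, for $\theta\in\Theta_+$ the function $S$ is smooth with polynomially bounded derivatives. Equation \eqref{eq:boot} then passes to the limit, and differentiating it repeatedly shows that $f$ is a Schwartz function.
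\end{proof}

\subsection{Indefinite observables}

We fix $\bar r$ as in Lemma~\ref{lem:mode}. On $\Theta_+$ the number $\Lambda$ is bounded above and below. Put
\[
 \epsilon_s=\Big(\frac s{8\Lambda}\Big)^3,\qquad w_s(k)=\br k^{-6}+s^4\br k^2 .
\]
Since $X^n\le1+X^4$ for $X\ge0$ and $0\le n\le4$,
\begin{equation}\label{eq:w}
 s^n\br k^{2n-6}\le w_s(k),\qquad 0\le n\le4 .
\end{equation}

\begin{proposition}[Positivity of the gain]\label{prop:obs}
There are $s_0\in(0,1]$, $c>0$ and a finite family $\mathcal F$ of test symbols, all positive at $k=0$, with the following properties.
\begin{enumerate}[(a)]
\item If $s_0\le s\le4$ and $\theta\in\Theta$, some $\varphi\in\mathcal F$ of order $2$ satisfies $\K\varphi\ge1$.
\item If $0<s<s_0$ and $\theta\in\Theta_+$, some $\varphi\in\mathcal F$ of order $6$ satisfies $\epsilon_s\le\varphi(0)/4$ and $\K(\varphi-\epsilon_s)\ge c\,w_s$.
\end{enumerate}
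\end{proposition}

\begin{proof}
We start with (b), which determines $s_0$. Given $\theta\in\Theta_+$, take $f$ from Lemma~\ref{lem:mode} with $s=1$. Then $\mathcal G_\theta\widehat f=(\gamma+2|k|^2)\widehat f>0$. By Lemma~\ref{lem:G}(c), $\mathcal G_\theta\varpi_6$ is bounded, and it is at least $8\Lambda\varpi_6$ outside a ball. For large $A$, the function $\varphi=A\widehat f+\varpi_6$ thus satisfies
\begin{equation}\label{eq:ideal}
 \mathcal G_\theta\varphi\ge c\br k^{-6},\qquad\varphi(0)>0 .
\end{equation}
By Lemma~\ref{lem:G}(a) with $p=6$, these inequalities persist, with a smaller $c$, when $f$ is smoothly cut off at a large radius and $\theta$ varies in a neighbourhood in $\Theta_+$. By compactness, finitely many test symbols give \eqref{eq:ideal} on all of $\Theta_+$. Each of them differs from $\varpi_6$ by a Schwartz function.

Put $y=s|k|^2/(8\Lambda)$, so that $|k|^{-6}=\epsilon_sy^{-3}$. For $|k|\ge1$, Lemma~\ref{lem:G} and \eqref{eq:w} give
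\begin{align*}
 \K(\varphi-\epsilon_s)
 &=16\Lambda|k|^{-6}-10\Lambda\epsilon_s-2s|k|^2(|k|^{-6}-\epsilon_s)+O(w_s/|k|)\\
 &=\Lambda\epsilon_s\big[16(1-y)(y^{-3}-1)+6\big]+O(w_s/|k|).
\end{align*}
The product $(1-y)(y^{-3}-1)$ is nonnegative. It behaves like $y^{-3}$ at $0$ and like $y$ at infinity. The main term is therefore at least $c\,\epsilon_s(y^{-3}+y)\ge c\,w_s$, and it dominates the error for $|k|\ge k_1$, with $k_1$ independent of $s$ and $\theta$. For $|k|\le k_1$ we have $\K(\varphi-\epsilon_s)=\mathcal G_\theta\varphi+O(s)$. Hence \eqref{eq:ideal} proves (b) if $s_0$ is small.

For (a), fix $(s,\theta)$ and take the corresponding $f$. By \eqref{eq:damping} and $\K\widehat f>0$, the function $\varphi=A\widehat f-3\varpi_2/s_0$ satisfies $\K\varphi\ge3$ and $\varphi(0)>0$ for large $A$. By \eqref{eq:Kbound} and \eqref{eq:star}, we may replace $f$ by a radial function in $C_c^\infty$ and keep $\K\varphi\ge2$ and $\varphi(0)>0$. By continuity, $\K\varphi\ge1$ for all nearby parameters. The compactness of $[s_0,4]\times\Theta$ finishes the proof.
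\end{proof}

\section{Commutator estimates for the scale operators}\label{sec:comm}

The bounds in this section hold for each realization at each fixed time. They show that differentiating an observable along generation $a$ costs its gradient $\la_a$, and not its amplitude.

Freeze the coefficients of the current windows, and regard $u_j(x)$ as a function of $x$ and of the centers $P_i^j$. Following \cite{FM26}, for a function of two points $x,y$ and of the centers, put
\[
 \D_aF=u_a(x)\cdot\nabla_xF+u_a(y)\cdot\nabla_yF+\sum_{j>a}\sum_iu_a(P_i^j)\cdot\nabla_{P_i^j}F .
\]
All the functions below depend locally on finitely many centers. For a word $I=(a_1,\dots,a_l)$ of generations, write
\[
 \D_I=\D_{a_1}\cdots\D_{a_l},\qquad F_I(x)=\D_Ix,\qquad
 \la_I=\prod_i\la_{a_i},\qquad r_I=\min_ir_{a_i}.
\]
Thus $F_\emptyset(x)=x$ and $F_{(a)}=u_a$. The field $F_I$ involves only the centers of the generations that occur in $I$. The next lemma extends the material derivative estimates of \cite{FM26} to all orders.

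\begin{lemma}[Sweeping]\label{lem:sweep}
For every word $I$ of length $l\ge1$ and every $n\ge0$,
\[
 |\nabla^nF_I|\le C_{l,n}\,\la_I\,r_I^{1-n}.
\]
\end{lemma}

\begin{proof}
For $l=1$ this is \eqref{eq:scaled}. Let $I=(I',b)$, so that $F_I=\D_{I'}u_b$, and put $Z=x-P_i^b$. For every nonempty word $H$,
\[
 \D_HZ=F_H(x)-\mathbf 1_{\{\max H<b\}}F_H(P_i^b).
\]
Indeed, a letter $a<b$ moves $P_i^b$ in the same way as it moves $x$. A letter $a\ge b$ annihilates every function of the centers of generations at most $b$.

Let $H$ be a subword of $I'$. On $|Z|\le Rr_b$ the induction hypothesis gives
\[
 |\nabla^n\D_HZ|\le C\la_H\min(r_H,r_b)^{1-n}.
\]
Here, when $\max H<b$ and $n=0$, we apply the mean value theorem to the difference.

By the chain rule, $\D_{I'}[W^\nu(Z/r_b)]$ is the sum, over the partitions of $I'$ into nonempty subwords $H_1,\dots,H_d$, of
\[
 r_b^{-d}\,(\nabla^dW^\nu)(Z/r_b)\,[\D_{H_1}Z,\dots,\D_{H_d}Z].
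\]
Each ratio $\min(r_{H_i},r_b)/r_b$ is at most $1$, and one of them equals $r_I/r_b$. The term is thus bounded by $C\la_{I'}r_I/r_b$, and each derivative in $x$ costs at most $C/r_I$. Multiply by the amplitude $\la_br_b$, and sum over the boundedly many wavelets whose support contains $x$.
\end{proof}

For an operator $T$ with matrix kernel $T(x,y)$, possibly depending on the centers, define the Lie derivative
\[
 (\LL_aT)(x,y)=\D_aT(x,y)+\nabla u_a(x)^{\mathsf T}\,T(x,y)+T(x,y)\,\nabla u_a(y).
\]
Equivalently, let $A_vB=-v\cdot\nabla B+(\nabla v)B$, which equals $\curl(v\times B)$ for divergence-free fields. Then $\LL_aT$ is $A_{u_a}^*T+TA_{u_a}$ plus the derivative of $T$ due to the motion of the finer centers by $u_a$. In particular, $\LL_a$ preserves symmetry.

Fix a test symbol $\varphi=\widehat g$ of order $p\in\{0,2,6\}$, and put $\Phi=\varphi(D)$. Let
\[
 \|T\|_{[p]}=\max_{n=0,\dots,4}\|T\|_{\HH^{n-p}\to\HH^n}.
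\]
Call a kernel \emph{elementary} if it has the form $f(x,y)g_1(x-y)$, where $f$ is smooth and jointly stationary and $g_1=z^{\mu'}\partial^\mu g$ with $|\mu|=|\mu'|\le3$. Write $[f]$ for the supremum of the derivatives of $f$ of order at most $14$, over all realizations and over $x-y$ in the unit neighbourhood of the support of $g$.

\begin{lemma}[Operator bounds]\label{lem:op}
An operator with an elementary kernel satisfies $\|T\|_{[p]}\le C[f]$. If $I$ has length at most $3$ and $r_I\ge\rho$, then the entries of $\LL_I\Phi$ are finite sums of elementary kernels with $|\nabla^nf|\le C_n\la_I\rho^{-n}$. In particular,
\[
 \|\LL_I\Phi\|_{[p]}\le C\rho^{-14}\la_I .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ near the support of $g$ and supported in its unit neighbourhood. Write
\[
 \chi(z)f(x,x-z)=\int_{\R^3}\widetilde f(x,q)e^{\mathrm iq\cdot z}\dd q .
\]
Then $|\nabla_x^n\widetilde f|\le C[f]\br q^{-10}$ for $n\le4$, and
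\[
 T=\int\widetilde f(x,q)\,\widehat g_1(D-q)\dd q .
\]
Since $|\mu|=|\mu'|$, we have $|\widehat g_1|\le C\br k^{-p}$. So $\widehat g_1(D-q)$ maps $\HH^{n-p}$ to $\HH^n$ with norm at most $C\br q^6$, and the integral converges.

For the second assertion, note that $\nabla\D_aF=\D_a\nabla F+\nabla F\,\nabla u_a$ for a vector field $F$. By the product rule,
\[
 (\LL_I\Phi)(x,y)=\sum\big(\D_{I_0}[g(x-y)]\big)\,\nabla F_{I_1}(x)^{\mathsf T}\,\nabla F_{I_2}(y),
\]
where the sum runs over the splittings of $I$ into three possibly empty subwords. The first factor is a sum, over the partitions of $I_0$ into $H_1,\dots,H_d$, of $\nabla^dg(x-y)$ applied to the $d$ vectors
\[
 F_{H_i}(x)-F_{H_i}(y)=\Big(\int_0^1\nabla F_{H_i}(y+t(x-y))\dd t\Big)(x-y).
\]
Each derivative of $g$ thus comes with one factor $x-y$. What remains is a product of gradients $\nabla F_H$, with $H$ running over a partition of $I$. Lemma~\ref{lem:sweep} bounds this product and its derivatives.
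\end{proof}

\section{Renewal averages and the corrected observable}\label{sec:corr}

We now show that $\K$ governs the mean evolution of $\br{B,\Phi B}$, with errors that are uniform in $\eta$, $J$ and time. The parameters $s$ and $\theta$ are those of Section~\ref{sec:rescale}. We assume $\ell$ so small that the unit neighbourhood of the support of $g$ lies in $\{|z|<1/(2\ell)\}$.

\subsection{The average over one window}

The kernel of $\LL_b\LL_b\Phi$ is quadratic in $u_b$ and involves no other generation. Let $\Gamma_b$ be one half of its mean when generation $b$ is freshly drawn.

\begin{lemma}\label{lem:fresh}
For $b\in\II$, $\Gamma_b$ is a deterministic convolution operator. If $r_j\ge\rho$, then
\[
 \|\Gamma_b\|_{[p]}\le C\rho^{-14}\la_b^2,\qquad \|\LL_j\Gamma_b\|_{[p]}\le C\rho^{-15}\la_j\la_b^2 .
\]
For divergence-free $B\in\HH$,
\begin{equation}\label{eq:symbol}
 \br{B,\Gamma_bB}=r_b^{2\alpha}\br{B,(G_{r_b}\varphi)(D)B}.
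\end{equation}
\end{lemma}

\begin{proof}
Write $r=r_b$. Averaging over the coefficients removes all cross terms, and averaging over the shifts turns the lattice sum into an integral. In (T) there is no contribution from two periodic copies of one wavelet when $|x-y|<1/(2\ell)$, because $R\ell_b\le1/4$. For such $x,y$, Plancherel's theorem gives
\begin{equation}\label{eq:cov}
 \E\,u_b(x)\otimes u_b(y)=\pi r^{2\alpha}\sum_\nu\int_{\R^3}m_r(q)\,U_\nu\otimes U_\nu\,\cos\big(q\cdot(x-y)\big)\dd q,
\end{equation}
where $U_\nu=e_\nu\times q$ and $\sum_\nu U_\nu\otimes U_\nu=|q|^2I-q\otimes q$.

The entries of $\Gamma_b$ are therefore sums of elementary kernels $f(z)g_1(z)$, with $z=x-y$ and $|\nabla^nf|\le C\la_b^2\rho^{-n}$. Applying $\LL_j$ either multiplies such a kernel by an entry of $\nabla u_j$, or differentiates it along $u_j(x)-u_j(y)$. As in Lemma~\ref{lem:op}, the result is a sum of elementary kernels, and both bounds follow.

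The operator $\Gamma_b$ depends linearly on the covariance near the support of $g$. By \eqref{eq:cov} it suffices to compute it for the wave $v=\sqrt2\,U\cos(q\cdot x+\vartheta)$, with $U\perp q$ and $\vartheta$ uniform. For this wave the operator is
\[
 \tfrac12\E\big[(A_v^*)^2\Phi+2A_v^*\Phi A_v+\Phi A_v^2\big].
\]
Let $B=Ve^{\mathrm ik\cdot x}$ with $V\in\mathbb C^3$, $V\cdot k=0$ and $k\ne0$. Direct calculation gives
\begin{gather*}
 A_vB=\frac{\mathrm i}{\sqrt2}\sum_\pm e^{\pm\mathrm i\vartheta}\big(\pm(V\cdot q)U-(U\cdot k)V\big)e^{\mathrm i(k\pm q)\cdot x},\\
 \E A_v^2B=-(U\cdot k)^2B .
\end{gather*}
We sum over $U=U_\nu$, integrate in $q$, and use the symmetry $q\mapsto-q$. The matrix symbol of $\Gamma_b$, evaluated on $V$, is then
\begin{multline*}
 \pi r^{2\alpha}\int_{\R^3}m_r(q)\Big[\big(2(|q|^2+k\cdot q)|V\cdot q|^2+|k\times q|^2|V|^2\big)\varphi(k+q)\\
 -|k\times q|^2|V|^2\varphi(k)\Big]\dd q .
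\end{multline*}
Let $q_\perp$ be the component of $q$ orthogonal to $k$. Then $|k\times q|=|k||q_\perp|$, and averaging over the rotations about $k$ replaces $|V\cdot q|^2$ by $\frac12|V|^2|q_\perp|^2$. The square bracket becomes $|V|^2|q_\perp|^2$ times the bracket in \eqref{eq:G}. On functions of $|q_\perp|$, the measure $\pi|q_\perp|^2\dd q_\perp$ on $\R^2$ acts as Lebesgue measure on $\R^4$. The expression therefore equals $r^{2\alpha}|V|^2G_r\varphi(k)$. By continuity this extends to $k=0$, and \eqref{eq:symbol} follows.
\end{proof}

\subsection{The corrected observable}

For $b\in\II$ let $h_b(t)\in(0,\tau_b]$ be the time left in the current window. The second-order weights of \cite{FM26} are
\[
 h_{ab}=\int_0^{\min(h_a,h_b)}(h_b-t')\dd t' .
\]
Between renewals, $\dot h_b=-1$ and $\dot h_{ab}=-h_b$. Moreover $0\le h_{ab}\le h_ah_b$ and $h_{bb}=h_b^2/2$. With $a$ and $b$ running over $\II$, define
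\begin{equation}\label{eq:Q}
 Q=\Phi+\sum_bh_b\LL_b\Phi+\sum_{a,b}h_{ab}\LL_a\LL_b\Phi-\sum_b\tau_bh_b\Gamma_b .
\end{equation}
This symmetric operator does not depend on the data of the fine generations. By \eqref{eq:scaled} and Lemmas~\ref{lem:op} and~\ref{lem:fresh}, for small $\kappa$,
\begin{equation}\label{eq:QPhi}
 \|Q-\Phi\|_{[p]}\le C\rho^{-14}(\kappa N+\kappa^2N^2)\le C\kappa^{1/2}.
\end{equation}

\begin{lemma}[No jumps in the mean]\label{lem:jump}
The function $t\mapsto\br{B(t),Q(t)B(t)}$ is continuous, and its initial value is $\br{B_0,\Phi B_0}$.
\end{lemma}

\begin{proof}
Consider a renewal time $t$. The field $B(t)$ is independent of the data drawn at $t$, so we may average $Q(t)$ over those data first.

Terms of \eqref{eq:Q} with no renewed index are continuous at $t$. Terms with a renewed index $b$ vanish just before $t$, because $h_b(t-)=0$. Just after $t$, the term $\LL_b\Phi$ and the mixed terms containing $b$ are linear in the new coefficients of generation $b$. The positions of the centers at time $t$ do not depend on these coefficients, so all these terms have mean zero. What remains is $\tau_b^2(\frac12\LL_b\LL_b\Phi-\Gamma_b)$, which has mean zero by definition. At $t=0$ the same argument applies with every generation renewed.
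\end{proof}

\subsection{The fine generations}

For $p=2$, a direct estimate of the effect of a fine generation gives $Cr_j^\alpha\|B\|^2$. This need not be small compared with the gain $\kappa\|B\|^2$. Independence supplies the missing factor $\kappa$.

\begin{lemma}\label{lem:fine}
Let $p=2$ and let $j$ be a fine generation. Then for all $T\ge0$
\[
 \int_0^T|\br{u_j\times B,\curl QB}|\dd t\le C\kappa r_j^\alpha\Big(\|B_0\|^2+\int_0^T\|B\|^2\dd t\Big).
\]
\end{lemma}

\begin{proof}
Write $r=r_j<1$ and $v=u_{<j}$. Then
\[
 |\nabla v|+r|\nabla^2v|\le C\la_j,\qquad |u_{\ge j}|\le Cr\la_j,\qquad\tau_j\le\kappa .
\]
By \eqref{eq:s} we have $s\ge1$, so \eqref{eq:short} applies. Fix a window of generation $j$ starting at $t_0$. On this window, let $\widetilde B$ solve the induction equation with velocity $v$ and $\widetilde B(t_0)=B(t_0)$. Both $\|B(t)\|$ and $\|\widetilde B(t)\|$ are at most $C\|B(t_0)\|$.

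The field $\widetilde B$, the operator $Q$ and the centers of generation $j$ are jointly independent of the coefficients of this window. Hence
\begin{equation}\label{eq:indep}
 \br{u_j\times\widetilde B,\curl Q\widetilde B}=0 .
\end{equation}

The difference $Z=B-\widetilde B$ vanishes at $t_0$ and solves
\[
 \partial_tZ=A_vZ+\kappa s\Delta Z+\curl(u_{\ge j}\times B).
\]
Put $w=(1-r^2\Delta)^{-1}Z$ and $Y^2=\br{Z,w}=\|w\|^2+r^2\|\nabla w\|^2$. Since $v\cdot\nabla$ is skew-symmetric and $A_v^*w=v\cdot\nabla w+(\nabla v)^{\mathsf T}w$,
\[
 \br{A_vZ,w}=\br{w,A_v^*w}+r^2\br{\nabla w,\nabla A_v^*w}\le C\la_jY^2 .
\]
Also $\br{\Delta Z,w}\le0$ and $|\br{u_{\ge j}\times B,\curl w}|\le C\la_j\|B\|Y$. As $\tau_j\la_j\le\kappa$, Gronwall's inequality gives
\[
 Y(t)\le C\kappa\|B(t_0)\|\qquad\text{throughout the window.}
\]

By \eqref{eq:indep},
\[
 \br{u_j\times B,\curl QB}=\br{Z,(\curl QB)\times u_j}+\br{u_j\times\widetilde B,\curl QZ}.
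\]
By \eqref{eq:QPhi}, $\|Q\|_{[2]}\le C$. The field $X=(\curl QB)\times u_j$ thus satisfies
\[
 \|X\|+r\|\nabla X\|\le Cr^\alpha\|QB\|_2\le Cr^\alpha\|B\|,
\]
and the first term is at most $Cr^\alpha Y\|B\|$ in absolute value. The second is bounded by $Cr^\alpha\|\widetilde B\|\|Z\|_{-1}$, and $\|Z\|_{-1}\le Y$ because $r<1$. Altogether,
\[
 |\br{u_j\times B,\curl QB}|\le C\kappa r^\alpha\|B(t_0)\|^2 .
\]
On the first window $B(t_0)=B_0$. On each later one, $\|B(t_0)\|\le C\|B(t-\tau_j)\|$ by \eqref{eq:short}. Integration in $t$ proves the lemma.
\end{proof}

\subsection{Summation over scales}

\begin{proposition}[Mean evolution]\label{prop:evol}
Let $\varphi$ be a test symbol of order $p\in\{0,2,6\}$. Assume that $p=2$ or that there are no fine generations. Then for all $t\ge0$
\begin{multline*}
 \Big|\br{B(t),\Phi B(t)}-\br{B_0,\Phi B_0}-\kappa\int_0^t\br{B,(\K\varphi)(D)B}\Big|\\
 \le C\kappa^{\alpha/32}\Big(\|B_0\|^2+\|B(t)\|_{-p/2}^2+\kappa\int_0^t\big(\|B\|_{-p/2}^2+s\|B\|_{1-p/2}^2\big)\Big).
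\end{multline*}
\end{proposition}

\begin{proof}
Let $j_+=\max\II$. Between two renewals of generation $j_+$, the operator $Q(t)$ is bounded on $\HH^1$ and is continuously differentiable in $t$ as an operator on $\HH$. This follows from the first assertion of Lemma~\ref{lem:op} and the smoothness of the centers in time. The product rule for variational solutions gives
\begin{multline}\label{eq:dt}
 \frac{\mathrm d}{\mathrm dt}\br{B,QB}=\Big\langle B,\Big(Q'+\sum_{j\le j_+}\LL_jQ\Big)B\Big\rangle+2\kappa s\br{\Delta B,QB}\\
 +2\sum_{j>j_+}\br{u_j\times B,\curl QB}.
\end{multline}
Here the motion of the centers is contained in the $\LL_j$, and $Q'$ comes from the weights alone:
\[
 Q'=-\sum_b\LL_b\Phi-\sum_{a,b}h_b\LL_a\LL_b\Phi+\sum_b\tau_b\Gamma_b .
\]
The first two sums cancel against $\sum_{j\in\II}\LL_j$ applied to the first two terms of \eqref{eq:Q}. Hence $Q'+\sum_{j\le j_+}\LL_jQ=\sum_b\tau_b\Gamma_b+\mathcal R$, with
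\[
 \mathcal R=\sum_{j\text{ coarse}}\LL_j\Big(\Phi+\sum_bh_b\LL_b\Phi\Big)
 +\sum_{j\le j_+}\LL_j\Big(\sum_{a,b}h_{ab}\LL_a\LL_b\Phi-\sum_b\tau_bh_b\Gamma_b\Big).
\]
The sum of $\la_j$ over the coarse generations is at most $CL^{-\beta}=C\kappa^2$. Its sum over $j\le j_+$ is at most $C/\rho$. Lemmas~\ref{lem:op} and~\ref{lem:fresh} therefore give
\[
 \|\mathcal R\|_{[p]}\le C\kappa^2N^2\rho^{-16}=C\kappa^{3/2}N^2\le C\kappa^{5/4}.
\]

By \eqref{eq:symbol} and $\tau_br_b^{2\alpha}=\kappa\theta_{r_b}r_b^{1+\alpha}$,
\[
 \sum_b\tau_b\br{B,\Gamma_bB}+2\kappa s\br{\Delta B,\Phi B}=\kappa\br{B,(\K\varphi)(D)B}.
\]
By \eqref{eq:QPhi}, the rest of the resistive term obeys
\[
 2\kappa s|\br{\Delta B,(Q-\Phi)B}|\le2\kappa s\|B\|_{1-p/2}\|(Q-\Phi)B\|_{1+p/2}\le C\kappa^{3/2}s\|B\|_{1-p/2}^2 .
\]
If there are fine generations, then $p=2$ and $s\ge1$. Their contribution is bounded by Lemma~\ref{lem:fine}, since $\sum_{j>j_+}r_j^\alpha\le C\rho^\alpha=C\kappa^{\alpha/32}$.

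Integrate \eqref{eq:dt} over $[0,t]$, using Lemma~\ref{lem:jump}. Finally replace $Q(t)$ by $\Phi$, which costs $C\kappa^{1/2}\|B(t)\|_{-p/2}^2$ by \eqref{eq:QPhi}.
\end{proof}

\section{Growth of the magnetic energy}\label{sec:proof}

It remains to insert the observables of Proposition~\ref{prop:obs} into the mean evolution, and to pass from ensemble averages to spatial ones.

\subsection{Proof of Theorem~\ref{thm:main}}

We use only the test symbols in $\mathcal F\cup\{1,\varpi_2\}$, so the constant in Proposition~\ref{prop:evol} is fixed. For $\kappa$ and $\ell_*$ below fixed thresholds, the support condition of Section~\ref{sec:corr} holds and the band contains every dyadic scale in $[1,\bar r]$. Thus $\theta\in\Theta$. We decrease $\kappa_0$ below whenever a multiple of $\kappa^{\alpha/32}$ has to be absorbed.

Each $\varphi\in\mathcal F$ satisfies $\varphi(k)\ge\varphi(0)-C\min(1,|k|^2)$, and the rescaled seed has wavevectors in $2\pi\ell\Z^3$. If the constant in \eqref{eq:seed} is small enough, then
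\begin{equation}\label{eq:init}
 \br{B_0,\varphi(D)B_0}\ge\tfrac12\varphi(0)\|B_0\|^2\qquad\text{for all }\varphi\in\mathcal F .
\end{equation}

\emph{Case 1: $s\ge s_0$.} This case contains all small Prandtl numbers, and $J=\infty$. Take $\varphi$ from Proposition~\ref{prop:obs}(a). It is bounded and $\K\varphi\ge1$. Proposition~\ref{prop:evol} with $p=2$ and \eqref{eq:init} give
\[
 y(t):=c\|B_0\|^2+\frac\kappa2\int_0^t\|B\|^2\le C\|B(t)\|^2 .
\]
Hence $y'\ge c\kappa y$, and $\|B(t)\|^2\ge ce^{c\kappa t}\|B_0\|^2$.

For the upper bound take $\varphi=\varpi_2$. By \eqref{eq:damping} and Proposition~\ref{prop:evol},
\[
 \|B(t)\|_{-1}^2+\kappa\int_0^t\|B\|^2\le C\|B_0\|^2+C\kappa\int_0^t\|B\|_{-1}^2 .
\]
Gronwall's inequality bounds the left side by $Ce^{C\kappa t}\|B_0\|^2$. For $t\ge\kappa$, \eqref{eq:short} then gives
\[
 \|B(t)\|^2\le\frac C\kappa\int_{t-\kappa}^t\|B\|^2\le C\kappa^{-2}e^{C\kappa t}\|B_0\|^2 .
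\]
For $t\le\kappa$ we use \eqref{eq:short} directly.

\emph{Case 2: $s<s_0$.} By \eqref{eq:s}, no generation has $r_j<1$. So $\theta\in\Theta_+$ and there are no fine generations. Take $\varphi$ from Proposition~\ref{prop:obs}(b). Apply Proposition~\ref{prop:evol} to $\varphi$ with $p=6$ and to the constant $1$ with $p=0$, and subtract $\epsilon_s$ times the second relation from the first. Since $\epsilon_s\le Cs^3$, \eqref{eq:w} bounds every error integrand by $C\br{B,w_s(D)B}$. Using \eqref{eq:init} and $\epsilon_s\le\varphi(0)/4$, we obtain
\[
 y(t):=c\|B_0\|^2+c\kappa\int_0^t\br{B,w_s(D)B}\le C\big(\|B(t)\|_{-3}^2+s^3\|B(t)\|^2\big).
\]
By \eqref{eq:w}, the right side is at most $C\br{B(t),w_s(D)B(t)}$, so $y'\ge c\kappa y$ almost everywhere. It is also at most $C\|B(t)\|^2$. Again $\|B(t)\|^2\ge ce^{c\kappa t}\|B_0\|^2$.

For the upper bound use $\varphi=1$, for which $\K1=10\Lambda-2s|k|^2$. The negative term absorbs the error containing $s\|\nabla B\|^2$, and
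\[
 \|B(t)\|^2\le C\|B_0\|^2+C\kappa\int_0^t\|B\|^2 .
\]
Gronwall's inequality completes this case.

In the original units $\kappa t$ becomes $\kappa\ell^{-\beta}t$, which lies between $\gamma_*t$ and $2\gamma_*t$. This proves \eqref{eq:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:K41}]
For $\alpha=1/3$ we have $\ell_*^{-4/3}=\min(\Rey,\kappa\Rm)$ and $\gamma_*=\kappa\ell_*^{-2/3}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:as}}

We return to the original units. For fixed $(t,\eta,B_0)$, the variable $X(\omega)=\int_{[0,1]^3}|B(x,t;\omega)|^2\dd x$ is bounded. By stationarity, the average in \eqref{eq:density} is the average of $X(\mathsf T_m\omega)$ over $m\in\{-n,\dots,n-1\}^3$. The action is ergodic in (W). By Wiener's ergodic theorem \cite{Wi39}, these averages converge almost surely to $\E X=\mathsf E(t)$.

Choose one event of probability one on which this holds for a countable dense set of triples $(t,\eta,B_0)$. The heat kernel and its gradient depend continuously in $L^1$ on $\eta t>0$, and $u$ is bounded uniformly in $\omega$. By \eqref{eq:duhamel}, the map $(t,\eta,B_0)\mapsto B(t)$ is therefore continuous into $L^2_{\rm uloc}$, uniformly in $\omega$. The square root of each average in \eqref{eq:density} is $1$-Lipschitz in the norm of $L^2_{\rm uloc}$, and $\mathsf E(t)$ is continuous in the triple for the same reason. Hence \eqref{eq:density} extends to all triples on the same event.\qed

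\begin{thebibliography}{99}

\bibitem{BGM24} M. Bagnara, F. Grotto and M. Maurelli, \emph{Anomalous regularization in Kazantsev--Kraichnan model}, preprint, 2024.

\bibitem{Ba50} G. K. Batchelor, \emph{On the spontaneous magnetic field in a conducting liquid in turbulent motion}, Proc. Roy. Soc. London A \textbf{201} (1950), 405--416.

\bibitem{BR93} P. H. Baxendale and B. L. Rozovskii, \emph{Kinematic dynamo and intermittence in a turbulent flow}, Geophys. Astrophys. Fluid Dyn. \textbf{73} (1993), 33--60.

\bibitem{BS14} P. Bhat and K. Subramanian, \emph{Fluctuation dynamo at finite correlation times and the Kazantsev spectrum}, arXiv:1406.4250.

\bibitem{BC04} S. Boldyrev and F. Cattaneo, \emph{Magnetic-field generation in Kolmogorov turbulence}, Phys. Rev. Lett. \textbf{92} (2004), 144501.

\bibitem{CSV26} M. Coti Zelati, M. Sorella and D. Villringer, \emph{Smooth autonomous fast dynamo action on the three-torus}, arXiv:2609.04153.

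\bibitem{DL26} C. De Lellis, \emph{An Obukhov--Corrsin--Yaglom law for a kinematic model of turbulence}, arXiv:2611.07076.

\bibitem{DFLM26} G. Del Nin, D. Faraco, S. Lindberg and F. Mengual, \emph{Turbulent dynamos on bounded domains and their generalization to the geometric transport equation}, arXiv:2605.20451.

\bibitem{FM26} C. Fefferman and S. Mayboroda, \emph{Richardson dispersion and anomalous dissipation for the random velocity model with controlled sweeping}, arXiv:2611.07694.

\bibitem{GS24} K. Gopalakrishnan and N. K. Singh, \emph{Small-scale dynamo with nonzero correlation time}, arXiv:2402.08366.

\bibitem{ISB26} M. Irshad, K. Subramanian and P. Bhat, \emph{Small-scale dynamo saturation across magnetic Prandtl numbers using the EDQNM closure}, arXiv:2607.02743.

\bibitem{J26} R. Jimenez, S. Mayboroda, C. De Lellis, D. N. Spergel and M. Engelstein, \emph{Eddies that ride the flow: a model of turbulence with Richardson dispersion and anomalous dissipation}, arXiv:2611.07121.

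\bibitem{Ka68} A. P. Kazantsev, \emph{Enhancement of a magnetic field by a conducting fluid}, Sov. Phys. JETP \textbf{26} (1968), 1031--1034.

\bibitem{PSV77} G. C. Papanicolaou, D. Stroock and S. R. S. Varadhan, \emph{Martingale approach to some limit theorems}, Duke Turbulence Conference, Duke Univ. Math. Ser. III, 1977.

\bibitem{Ri19} F. Rincon, \emph{Dynamo theories}, J. Plasma Phys. \textbf{85} (2019); arXiv:1903.07829.

\bibitem{Ro26} K. Rowan, \emph{An AI-discovered smooth random fast dynamo on $\mathbb T^3$}, arXiv:2608.20105.

\bibitem{S07} A. A. Schekochihin, A. B. Iskakov, S. C. Cowley, J. C. McWilliams, M. R. E. Proctor and T. A. Yousef, \emph{Fluctuation dynamo and turbulent induction at low magnetic Prandtl numbers}, New J. Phys. \textbf{9} (2007), 300.

\bibitem{SK01} A. A. Schekochihin and R. M. Kulsrud, \emph{Finite-correlation-time effects in the kinematic dynamo problem}, arXiv:astro-ph/0002175.

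\bibitem{VK86} S. I. Vainshtein and L. L. Kichatinov, \emph{The dynamics of magnetic fields in a highly conducting turbulent medium and the generalized Kolmogorov--Fokker--Planck equations}, J. Fluid Mech. \textbf{168} (1986), 73--87.

\bibitem{Vi02} D. Vincenzi, \emph{The Kraichnan--Kazantsev dynamo}, J. Stat. Phys. \textbf{106} (2002), 1073--1091.

\bibitem{Wi39} N. Wiener, \emph{The ergodic theorem}, Duke Math. J. \textbf{5} (1939), 1--18.

\bibitem{Ze57} Ya. B. Zeldovich, \emph{The magnetic field in the two-dimensional motion of a conducting turbulent liquid}, Sov. Phys. JETP \textbf{4} (1957), 460--462.

\end{thebibliography}

\end{document}
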